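\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Surf}{Surf}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{\bf Twisted spectra, covering radii and exact covering systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, in every dimension $d$, the non-hollow lattice polytopes whose covering radius is as large as possible. The maximum is $d/2$, as conjectured by Codenotti, Santos and Schymura. Up to a refinement of the lattice, the polytopes which attain it are the iterated direct sums of explicit simplices attached to the partitions of $\Z$ into arithmetic progressions. The conjectured list of extremal polytopes involves only terminal simplices and no refinement. We show that it is incomplete for $d\geq 4$, and that it is complete up to a refinement of the lattice if and only if $d\leq 11$. The main tool is the Newton spectrum of a polytope with respect to a translated lattice.
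\end{abstract}

\section{Introduction}

Let $N$ be a lattice of rank $d\geq 1$ and let $P$ be a full dimensional lattice polytope in $N_{\R}=N\otimes\R$. Its {\em covering radius} is
$$\mu(P,N):=\min\{t\geq 0,\ tP+N=N_{\R}\}.$$
This number is at most $d$, with equality for a unimodular simplex. One expects a much better bound if $P$ is {\em non-hollow}, that is if it has an interior lattice point. The basic example is the {\em terminal simplex} $T_d=\conv(\varepsilon_1,\dots,\varepsilon_d,-\varepsilon_1-\dots-\varepsilon_d)$, where $(\varepsilon_i)$ is the canonical basis of $\Z^d$. Gonz\'alez Merino and Schymura show in \cite{GS} that $\mu(T_d,\Z^d)=d/2$. Codenotti, Santos and Schymura conjecture in \cite[Conjecture A]{CSS} that every non-hollow lattice polytope satisfies
\begin{equation}\label{eq:bound}
\mu(P,N)\leq \frac d2,
\end{equation}
with equality exactly for the polytopes obtained from terminal simplices by direct sums and lattice translations. They prove this for $d\leq 3$, where there are respectively one, three and nine extremal polytopes. They also show that (\ref{eq:bound}) is equivalent to a conjecture of \cite{GS} on the covering minima, in the sense of \cite{KL}, of terminal simplices. Recent upper bounds for covering minima are given by Krivoku\'ca in \cite{Kr}, where both conjectures are still open.

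On the arithmetic side, an {\em exact covering system} is a partition of $\Z$ into residue classes $r_i \bmod n_i$, $i=0,\dots,d$. The simplest ones are obtained by repeatedly splitting a class into equal parts, but there are others (see \cite{Por}, \cite{GGRS}). The purpose of this paper is to find all the equality cases in (\ref{eq:bound}), and they turn out to be governed by these systems.

Consider an exact covering system with $d\geq 1$. Because the classes are disjoint, we can choose for each $i<j$ a positive integer $e_{ij}$ such that
\begin{equation}\label{eq:witness}
e_{ij}\mid\gcd(n_i,n_j)\quad\mbox{and}\quad e_{ij}\nmid r_i-r_j .
\end{equation}
The {\em covering simplex} defined by these data is the simplex with vertices $n_0\varepsilon_0,\dots,n_d\varepsilon_d$ in $\R^{d+1}/\R\one$, where $\one=(1,\dots,1)$. Its lattice is the image of
\begin{equation}\label{eq:Gammae}
\Gamma_e:=\{a\in\Z^{d+1},\ a_i\equiv a_j \bmod e_{ij}\ \mbox{for all}\ i<j\}.
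\end{equation}
For instance, $r_i=i$ and $n_i=e_{ij}=d+1$ give $T_d$. A {\em tree sum} of simplices is built one simplex at a time: each new simplex is placed in new coordinate directions and is centered at a lattice point of the polytope already constructed (Definition \ref{def:tree}).

\begin{theorem}\label{theo:main}
Let $P$ be a lattice polytope in $N_{\R}$ with the origin in its interior. Then $\mu(P,N)\leq d/2$. Equality holds if and only if there is a lattice $N'\supseteq N$ in $N_{\R}$ such that $(P,N')$ is a tree sum of covering simplices.
\end{theorem}

The comparison with the conjectured list is as follows.

\begin{theorem}\label{theo:terminal}
In Theorem \ref{theo:main}, covering simplices can be replaced by terminal simplices if and only if $d\leq 11$. For every $d\geq 4$, there is a polytope of covering radius $d/2$ for which one cannot take $N'=N$, and which is not in the list of \cite[Conjecture A]{CSS}.
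\end{theorem}

The proof rests on the fact that the covering radius can be read from a spectrum. Let $\nu$ be the gauge function of $P$. There are three steps:
\begin{itemize}
\item for $x\in N_{\R}$, we write $(1-z)^d\sum_{v\in x+N}z^{\nu(v)}$ as a finite sum $\sum_i z^{\alpha_i}$, the {\em twisted spectrum} of $P$. The covering radius is the maximum over $x$ of the smallest exponent. We show that the mean value of the exponents is always $d/2$ (Theorem \ref{theo:mean}). This gives (\ref{eq:bound}), and equality holds exactly when some twisted spectrum has variance zero;
\item for a simplex, we show that a twisted spectrum of variance zero amounts to a family of exact covering systems (Proposition \ref{prop:simplex});
\item in general, variance zero forces $P$ to be minimal among the non-hollow polytopes with the same interior point. This allows us to split off a simplex, once the lattice is refined (Proposition \ref{prop:split}).
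\end{itemize}

The case $d=2$ already shows the dictionary. An exact covering system with three classes has moduli $(3,3,3)$ or $(2,4,4)$. These give the two extremal triangles of \cite{CSS}. The third extremal polygon is the sum of two segments, each attached to the partition of $\Z$ into even and odd numbers.

Last, \cite[Conjecture C]{CSS} is a discrete analogue of an inequality of Hadwiger, for simplices whose vertices need not be lattice points. We prove it and describe its equality cases by tilings of the real line (Theorem \ref{theo:Hadwiger}). We do not treat the bound predicted by \cite[Conjecture D]{CSS} for polytopes with two or more interior lattice points.

Section \ref{sec:framework} collects the elementary facts that we need. The twisted spectrum is studied in Section \ref{sec:spectrum}. Extremal simplices are described in Section \ref{sec:simplices}, and Theorem \ref{theo:main} is proved in Section \ref{sec:classification}. Theorem \ref{theo:terminal} is proved in Section \ref{sec:terminal}, and Section \ref{sec:Hadwiger} deals with the discrete Hadwiger inequality.

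Several ingredients come from earlier work. The untwisted series ($x=0$) is Stapledon's weighted $\delta$-vector \cite{Sta} and Douai's geometric spectrum \cite{Dou}. In that case the mean value $d/2$ follows from a symmetry, which is lost for general $x$. Translated lattices occur in the work of Adolphson and Sperber on twisted exponential sums \cite{AS}. The behaviour of the covering radius under projections and direct sums is taken from \cite[Section 2]{CSS}, and the decomposition of the vertex set in Section \ref{sec:classification} is a step of Reay's decomposition of positive bases \cite{Reay}.

\section{Polytopes and covering systems (framework)}\label{sec:framework}

\subsection{Gauge function and covering radius}

A {\em pair} $(P,N)$ consists of a lattice $N$ of positive rank and a polytope $P\subset N_{\R}$ with vertices in $N$ and with the origin in its interior. Pairs are considered up to linear isomorphism. Unless otherwise specified, the rank is denoted by $d$. We write $\Vol$ for the volume which gives the value $1$ to a unimodular simplex, and $\{t\}$ for the fractional part of $t$.

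The gauge function $\nu_P(v):=\min\{t\geq 0,\ v\in tP\}$ is subadditive, and it is linear on the cone over each facet of $P$. Put
$$\delta_P(x):=\min_{v\in x+N}\nu_P(v).$$
We have $x\in tP+N$ if and only if $\delta_P(x)\leq t$, hence $\mu(P,N)=\max_x\delta_P(x)$. Notice that $\mu(P,N)\geq\mu(P,N')$ if $N\subseteq N'$.

\begin{definition}\label{def:extremal}
A point $x\in N_{\R}$ is a deep hole of the pair $(P,N)$ if $\nu_P(v)\geq d/2$ for all $v\in x+N$. The pair is extremal if it has a deep hole.
\end{definition}

\noindent By Corollary \ref{coro:bound} below, a pair is extremal if and only if $\mu(P,N)=d/2$.

\subsection{Tree sums}

Let $(P_1,N_1)$ and $(P_2,N_2)$ be pairs and let $o\in P_1\cap N_1$. Their {\em gluing at $o$} is
$$P:=\conv\big(P_1\cup(o+P_2)\big),\qquad N:=N_1\oplus N_2 .$$
This is again a pair, because $P$ contains $(1-s)P_1+s(o+P_2)$, which is a neighbourhood of the origin for small $s>0$. In the terminology of \cite{CSS}, $P-o$ is the direct sum of $P_1-o$ and $P_2$.

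\begin{definition}\label{def:tree}
Let $(S_1,N_1),\dots,(S_k,N_k)$ be pairs, where the $S_j$ are simplices. Put $Q_1:=S_1$ and, for $j\geq 2$, let $Q_j$ be the gluing of $Q_{j-1}$ and $S_j$ at a lattice point $o_j$ of $Q_{j-1}$. The pair $(Q_k,N_1\oplus\dots\oplus N_k)$ is a tree sum of the $(S_j,N_j)$.
\end{definition}

\noindent The gluing of two tree sums at $o$ is a tree sum of the same simplices: list the simplices of the first one, then those of the second one, with their centers translated by $o$.

The next lemma is a special case of \cite[Corollary 2.2]{CSS}.

\begin{lemma}\label{lemma:gluing}
A gluing of two extremal pairs is extremal.
\end{lemma}
\begin{proof}
Let $l$ and $m$ be the dimensions of $P_1$ and $P_2$, and let $x_1$ and $x_2$ be deep holes. Take $v_1\in x_1+\frac m2 o+N_1$ and $v_2\in x_2+N_2$, and assume that $v_1+v_2\in tP$. There is $s\in[0,t]$ such that $v_2\in sP_2$ and $v_1\in so+(t-s)P_1$. The first relation gives $s\geq m/2$. Since $o\in P_1$, the second one then gives $v_1-\frac m2 o\in(t-\frac m2)P_1$. Thus $t-\frac m2\geq\frac l2$, and $x_1+\frac m2 o+x_2$ is a deep hole.
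\end{proof}

\subsection{Exact covering systems}

For positive integers $n_i$ and arbitrary integers $r_i$, we say that the system $(r_i\bmod n_i)_{0\leq i\leq d}$ is {\em exact} if these classes form a partition of $\Z$. Equivalently, they are pairwise disjoint and $\sum_i 1/n_i=1$. Exactness is preserved if we add the same integer to all the $r_i$, or change all their signs. The identity below is classical, see for instance \cite{Fra}.

\begin{lemma}\label{lemma:sawtooth}
Let $(r_i\bmod n_i)_{0\leq i\leq d}$ be exact. Then
\begin{equation}\label{eq:sawtooth}
\sum_{i=0}^d\Big\{\frac{r_i+t}{n_i}\Big\}=\frac d2+\{t\}\qquad\mbox{for all}\ t\in\R.
\end{equation}
In particular $\sum_i r_i/n_i\in\frac d2+\Z$. Moreover, if $S=\conv(b_0,\dots,b_d)$ is a $d$-simplex such that $\sum_i b_i/n_i=0$, we have $\nu_S(\sum_i\frac{r_i}{n_i}b_i)\geq\frac d2$.
\end{lemma}
\begin{proof}
Both sides of (\ref{eq:sawtooth}) are right continuous, have slope $1$ outside $\Z$, and drop by $1$ at each integer. Their difference is therefore constant. It is zero because both sides are periodic with mean value $(d+1)/2$.

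For the last assertion, take $t:=-\min_i r_i$. The vector under consideration is equal to $\sum_i\frac{r_i+t}{n_i}b_i$. These coefficients are non-negative and one of them is zero, so the gauge of the vector is their sum. By (\ref{eq:sawtooth}), this sum is at least $d/2$.
\end{proof}

\section{The twisted spectrum of a polytope}\label{sec:spectrum}

In this section $(P,N)$ is a pair, $\nu=\nu_P$ and $x\in N_{\R}$.

\subsection{Definition and fundamental domains}

\begin{definition}
The twisted spectrum of $P$ at $x$ is the function of $z\in(0,1)$ given by
$$\Spec_{P,x}(z):=(1-z)^d\sum_{v\in x+N}z^{\nu(v)}.$$
\end{definition}

We compute it with fundamental parallelepipeds, as in \cite[Section 4]{Dou}, but we use half-open cones as in \cite{KV}. Triangulate the boundary of $P$ without adding vertices, and let $\Delta$ be the fan of cones over this triangulation. We write $\Delta(k)$ for its set of $k$-dimensional cones. The generators of a cone $\sigma$ are the vertices of $P$ that it contains, and $N_\sigma$ is the group that they generate.

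Choose $\xi\in N_{\R}$ outside the hyperplanes spanned by the cones of $\Delta(d-1)$. Let $\sigma\in\Delta(d)$ have generators $b_1,\dots,b_d$ and let $q_1^\sigma,\dots,q_d^\sigma$ be the dual basis, so that $\nu=\sum_i q_i^\sigma$ on $\sigma$. Put $I_i:=[0,1)$ if $q_i^\sigma(\xi)>0$ and $I_i:=(0,1]$ if $q_i^\sigma(\xi)<0$, and define
$$B_\xi(\sigma):=\{v\in x+N,\ q_i^\sigma(v)\in I_i\ \mbox{for}\ i=1,\dots,d\}.$$
This is a set of representatives of $x+N$ modulo $N_\sigma$.

\begin{lemma}\label{lemma:box}
We have $\Spec_{P,x}(z)=\sum_{\sigma\in\Delta(d)}\sum_{v\in B_\xi(\sigma)}z^{\nu(v)}$.
\end{lemma}
\begin{proof}
For each $v$, there is exactly one $\sigma\in\Delta(d)$ whose interior contains $v+s\xi$ for all small $s>0$. This condition on $\sigma$ means that $q_i^\sigma(v)\in I_i+\Z_{\geq 0}$ for all $i$. Hence $x+N$ is the disjoint union of the sets $v+\sum_i\Z_{\geq 0}b_i$, for $\sigma\in\Delta(d)$ and $v\in B_\xi(\sigma)$. The sum of $z^{\nu}$ over such a set is $z^{\nu(v)}(1-z)^{-d}$.
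\end{proof}

Since $\sum_{\sigma\in\Delta(d)}[N:N_\sigma]=\Vol(P)$, we can write $\Spec_{P,x}(z)=\sum_{i=1}^{\Vol(P)}z^{\alpha_i}$. The smallest exponent is $\delta_P(x)$.

\subsection{The mean value}

\begin{theorem}\label{theo:mean}
For every $x\in N_{\R}$ we have $\sum_i(\alpha_i-\frac d2)=0$.
\end{theorem}
\begin{proof}
By Lemma \ref{lemma:box}, the sum is equal to
\begin{equation}\label{eq:walls}
\sum_{\sigma\in\Delta(d)}\ \sum_{i=1}^d\ \sum_{v\in B_\xi(\sigma)}\Big(q_i^\sigma(v)-\frac12\Big).
\end{equation}
Attach to $(\sigma,i)$ the facet $\tau$ of $\sigma$ on which $q_i^\sigma$ vanishes. Each $\tau\in\Delta(d-1)$ arises exactly twice, and we show that its two contributions cancel.

Let $u:N\to\Z$ be the surjective linear form which vanishes on $\tau$ and satisfies $u(\xi)>0$. Put $s:=\{u(x)\}$ and $k:=[N\cap\ker u:N_\tau]$. Let $\sigma^+$ and $\sigma^-$ be the maximal cones adjacent to $\tau$. Let $b^+$ and $b^-$ be their remaining generators, labelled so that $h^+:=u(b^+)$ and $h^-:=-u(b^-)$ are positive. The form $u$ induces surjections $N/N_{\sigma^\pm}\to\Z/h^\pm\Z$. Their kernels are isomorphic to $(N\cap\ker u)/N_\tau$ and have order $k$.

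On $\sigma^+$ the relevant coordinate is $u/h^+$, with interval $[0,1)$. So $u$ takes on $B_\xi(\sigma^+)$ each of the values $s+j$, $0\leq j<h^+$, exactly $k$ times. The contribution to (\ref{eq:walls}) is
$$k\sum_{j=0}^{h^+-1}\Big(\frac{s+j}{h^+}-\frac12\Big)=k\Big(s-\frac12\Big).$$
On $\sigma^-$ the coordinate is $-u/h^-$, with interval $(0,1]$. So $-u$ takes on $B_\xi(\sigma^-)$ each of the values $1-s+j$, $0\leq j<h^-$, exactly $k$ times, and the contribution is $k(\frac12-s)$.
\end{proof}

\begin{corollary}\label{coro:bound}
We have $\mu(P,N)\leq d/2$. A point $x$ is a deep hole if and only if $\Spec_{P,x}(z)=\Vol(P)\,z^{d/2}$.
\end{corollary}
\begin{proof}
The smallest exponent $\delta_P(x)$ is at most the mean value, with equality if and only if all the exponents are equal.
\end{proof}

\subsection{Rigidity of extremal polytopes}

\begin{corollary}\label{coro:rigid}
Let $x$ be a deep hole and let $\sigma\in\Delta(d)$. If $v\in x+N$ satisfies $0\leq q_i^\sigma(v)\leq 1$ for all $i$, then $\nu(v)=d/2$ and $0<q_i^\sigma(v)<1$ for all $i$.
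\end{corollary}
\begin{proof}
We may choose $\xi$ such that $q_i^\sigma(\xi)<0$ exactly when $q_i^\sigma(v)=1$. Then $v\in B_\xi(\sigma)$, and $\nu(v)=d/2$ by Lemma \ref{lemma:box} and Corollary \ref{coro:bound}. If $q_i^\sigma(v)$ were $0$ or $1$, the same argument would apply to $v+b_i$ or to $v-b_i$, whose gauge is $\frac d2\pm1$.
\end{proof}

\begin{corollary}\label{coro:minimal}
Let $(P,N)$ be extremal.
\begin{enumerate}
\item The polytope $P$ is reflexive. In particular, the origin is its only interior lattice point.
\item If $(Q,N)$ is a pair such that $Q\subseteq P$, then $Q=P$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $x$ be a deep hole. Let $u$ be the linear form equal to $1$ on a given facet of $P$, and let $\sigma\in\Delta(d)$ have its generators in this facet. Each $v\in x+N$ is congruent modulo $N_\sigma$ to an element of $B_\xi(\sigma)$, so $u(v)\in\frac d2+\Z$. Thus $u$ is integral on $N$, which gives the first point.

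For the second one, $x$ is also a deep hole of $Q$ because $\nu_Q\geq\nu_P$. Let $F$ be a facet of $Q$. By Corollary \ref{coro:rigid} applied to $Q$, there is $v\in x+N$ such that $y:=\frac2d v$ is in the relative interior of $F$. Since $\nu_P(v)\geq d/2$, the point $y$ is on the boundary of $P$. A supporting hyperplane of $P$ at $y$ also supports $Q$ at $y$, hence contains $F$. So $P$ satisfies every facet inequality of $Q$, and $P\subseteq Q$.
\end{proof}

\section{Extremal simplices}\label{sec:simplices}

In this section $(S,N)$ is a pair and $S=\conv(b_0,\dots,b_d)$ is a simplex. We denote by $\lambda_i>0$ the barycentric coordinates of the origin: $\sum_i\lambda_ib_i=0$ and $\sum_i\lambda_i=1$.

\begin{proposition}\label{prop:simplex}
A point $x$ is a deep hole of $(S,N)$ if and only if the numbers $n_i:=1/\lambda_i$ are integers and every $v\in x+N$ can be written $v=\sum_i\frac{r_i}{n_i}b_i$, where $(r_i\bmod n_i)$ is exact.
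\end{proposition}
\begin{proof}
The condition is sufficient by Lemma \ref{lemma:sawtooth}. Conversely, let $x$ be a deep hole, let $v=\sum_iq_ib_i\in x+N$ and put
$$\varphi(t):=\sum_{i=0}^d\{q_i+t\lambda_i\}.$$
Call $t$ a {\em jump of index $i$} if $q_i+t\lambda_i\in\Z$. For such a $t$, the point $\sum_j\{q_j+t\lambda_j\}b_j$ belongs to $x+N$ and to the parallelepiped spanned by the $b_j$, $j\neq i$. By Corollary \ref{coro:rigid}, we have $\varphi(t)=d/2$, and $t$ is not a jump of any other index.

Thus $\varphi$ has slope $1$ between the jumps, drops by exactly $1$ at each jump, and takes the same value at all of them. Two consecutive jumps are therefore at distance $1$. Replacing each $q_i$ by $q_i+t_0\lambda_i$ does not change $v$, so we may assume that the set of jumps is $\Z$. The jumps of index $i$ form the progression $-n_iq_i+n_i\Z$, and these progressions partition $\Z$. Hence $n_i$ and $r_i:=n_iq_i$ are integers and $(r_i\bmod n_i)$ is exact.
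\end{proof}

Assume that $(S,N)$ is extremal. Write a deep hole as $x=\sum_i\frac{r_i}{n_i}b_i$, with $(r_i\bmod n_i)$ exact, and put
\begin{equation}\label{eq:Gamma}
\Gamma:=\Big\{a\in\Z^{d+1},\ \sum_i\frac{a_i}{n_i}b_i\in N\Big\}.
\end{equation}
This group contains $\one$ and the vectors $n_i\varepsilon_i$.

\begin{corollary}\label{coro:Gamma}
The map $a\mapsto\sum_i\frac{a_i}{n_i}b_i$ sends $\Gamma$ onto $N$, and $(r_i+a_i\bmod n_i)$ is exact for every $a\in\Gamma$.
\end{corollary}
\begin{proof}
Every element of $N$ is a difference of two elements of $x+N$, so the first assertion follows from Proposition \ref{prop:simplex}. Let $a\in\Gamma$. By the same proposition, the point $\sum_i\frac{r_i+a_i}{n_i}b_i$ of $x+N$ is represented by an exact system. Two integer vectors which represent the same point differ by an element of $\Z\one$, so $(r_i+a_i\bmod n_i)$ is exact too.
\end{proof}

\begin{theorem}\label{theo:simplex}
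The pair $(S,N)$ is extremal if and only if $(S,N')$ is a covering simplex for some lattice $N'\supseteq N$.
\end{theorem}
\begin{proof}
Consider a covering simplex, with vertices $b_i=n_i\varepsilon_i$. We have $b_i\in\Gamma_e$, and $\sum_ib_i/n_i=0$ in $\R^{d+1}/\R\one$. Let $a\in\Gamma_e$. By (\ref{eq:witness}) and (\ref{eq:Gammae}), $e_{ij}$ does not divide $(r_i+a_i)-(r_j+a_j)$. The classes $r_i+a_i\bmod n_i$ are thus pairwise disjoint, and they form an exact system because $\sum_i1/n_i=1$. By Proposition \ref{prop:simplex}, the image of $(r_0,\dots,r_d)$ is a deep hole. It remains one for any sublattice which contains the vertices.

Conversely, assume that $(S,N)$ is extremal. Let $e_{ij}$ be the positive generator of the group $\{a_i-a_j,\ a\in\Gamma\}$. It divides $n_i$ and $n_j$. It does not divide $r_i-r_j$: otherwise $r_i+a_i=r_j+a_j$ for some $a\in\Gamma$, which contradicts Corollary \ref{coro:Gamma}. So (\ref{eq:witness}) holds and $\Gamma\subseteq\Gamma_e$. The isomorphism $\R^{d+1}/\R\one\to N_{\R}$ which sends $n_i\varepsilon_i$ to $b_i$ maps the corresponding covering simplex to $S$, and its lattice to a lattice containing $N$.
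\end{proof}

\begin{example}
For $d=3$, the exact covering systems give the following simplices.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
moduli & $(4,4,4,4)$ & $(2,6,6,6)$ & $(3,3,6,6)$ & $(2,4,8,8)$\\ \hline
$\Vol(S)$ & $4$ or $8$ & $6$ & $6$ & $8$\\ \hline
\end{tabular}
\end{center}
In the first column we take $r_i=i$. The choice $e_{ij}=4$ for all $i<j$ gives $T_3$, and the choice $e_{02}=e_{13}=4$, $e_{ij}=2$ otherwise gives a lattice twice as fine. These are five of the nine extremal polytopes found in \cite{CSS}. The other four are tree sums which are not simplices.
\end{example}

\section{Classification of extremal polytopes}\label{sec:classification}

Let $N_{\R}=L\oplus E$ be a decomposition into rational subspaces. We write $v=v_1+v_2$ accordingly, and we denote by $N_1\subset L$ and $N_2\subset E$ the projections of $N$. These are lattices and $N\subseteq N_1\oplus N_2$. The inclusion may be strict, and this is where the refinement in Theorem \ref{theo:main} comes from.

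\begin{proposition}\label{prop:split}
Let $(P,N)$ be extremal and assume that $P$ is not a simplex. There is a decomposition $N_{\R}=L\oplus E$ into non-zero rational subspaces such that $(P,N_1\oplus N_2)$ is a gluing of an extremal pair $(P_1,N_1)$ and an extremal simplex $(S,N_2)$.
\end{proposition}
\begin{proof}
{\em Step 1: the decomposition.} Let $V$ be the set of vertices of $P$. Call a subset of $V$ {\em balanced} if the convex cone that it generates is a linear subspace; the empty set is balanced. Let $V'$ be maximal among the proper balanced subsets of $V$, and let $L$ be its span. By Corollary \ref{coro:minimal} we have $L\neq N_{\R}$. The set $V\cap L$ is then proper and balanced, so it is equal to $V'$.

The images in $N_{\R}/L$ of the elements of $V\setminus V'$ are non-zero, and they generate this space as a convex cone. Choose a linear relation between these images with positive coefficients and with minimal non-empty support $W\subseteq V\setminus V'$. The set $V'\cup W$ is balanced, hence $W=V\setminus V'$. By minimality of its support, the relation is the only one up to a scalar. Put $l:=\dim L$ and $m:=d-l$. We can thus write $W=\{b_0,\dots,b_m\}$, and there are $\lambda_i>0$ of sum $1$ such that
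$$o:=\sum_{i=0}^m\lambda_ib_i\in L .$$
We have $l\geq1$ because $P$ is not a simplex. Let $E$ be the span of the vectors $b_i-o$. It has dimension at most $m$ and maps onto $N_{\R}/L$, so $N_{\R}=L\oplus E$. The two components of $b_i$ are $o$ and $b_i-o$. Put
$$P':=\conv(V'),\qquad P_1:=\conv(V'\cup\{o\}),\qquad S:=\conv(b_0-o,\dots,b_m-o).$$
Then $(P',N\cap L)$, $(P_1,N_1)$ and $(S,N_2)$ are pairs, $P'\subseteq P_1\subseteq P$, and $P$ is the gluing of $P_1$ and $S$ at $o$. Let $x$ be a deep hole of $(P,N)$.

\medskip
{\em Step 2: $x_2$ is a deep hole of $(S,N_2)$.} Every element of $x_2+N_2$ is the component $v_2$ of some $v\in x+N$. Write $v_2=\sum_iq_i(b_i-o)$ with $q_i\geq0$ and $\sum_iq_i=\nu_S(v_2)$. Then $y:=v-\sum_iq_ib_i$ belongs to $L$. By Corollary \ref{coro:bound} applied to $P'$, there is $w\in N\cap L$ such that $\nu_{P'}(y+w)\leq l/2$. By subadditivity,
$$\frac d2\leq\nu_P(v+w)\leq\frac l2+\nu_S(v_2),$$
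hence $\nu_S(v_2)\geq m/2$.

\medskip
{\em Step 3: $x_1-\frac m2o$ is a deep hole of $(P_1,N_1)$.} Every element of $x_1+N_1$ is the component $v_1$ of some $v\in x+N$. By Step 2 and Proposition \ref{prop:simplex}, we have $\lambda_i=1/n_i$ and
$$v_2=\sum_{i=0}^m\frac{r_i}{n_i}(b_i-o),$$
where $(r_i\bmod n_i)$ is exact. Adding an integer $k$ to all the $r_i$ preserves $v_2$ and exactness, and it adds $k$ to $\sum_ir_i/n_i$. By Lemma \ref{lemma:sawtooth}, we may therefore assume that $\sum_ir_i/n_i=m/2$. We then get
$$v-\sum_i\Big\lfloor\frac{r_i}{n_i}\Big\rfloor b_i=\Big(v_1-\frac m2o\Big)+\sum_i\Big\{\frac{r_i}{n_i}\Big\}b_i .$$
The left hand side belongs to $x+N$, and $\sum_i\{r_i/n_i\}=m/2$ by (\ref{eq:sawtooth}). Thus
$$\frac d2\leq\nu_{P_1}\Big(v_1-\frac m2o\Big)+\frac m2,$$
which is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The inequality is Corollary \ref{coro:bound}. If $(P,N')$ is a tree sum of covering simplices, it is extremal by Theorem \ref{theo:simplex} and Lemma \ref{lemma:gluing}. For $N\subseteq N'$ we get $d/2\geq\mu(P,N)\geq\mu(P,N')\geq d/2$.

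For the converse we use induction on $d$. If $P$ is a simplex, in particular if $d=1$, we apply Theorem \ref{theo:simplex}. Otherwise we apply Proposition \ref{prop:split}. By induction there are lattices $N_1'\supseteq N_1$ and $N_2'\supseteq N_2$ for which $P_1$ and $S$ are tree sums of covering simplices. Their gluing $(P,N_1'\oplus N_2')$ is such a tree sum as well, and its lattice contains $N$.
\end{proof}

\section{Covering simplices {\em vs} terminal simplices}\label{sec:terminal}

Theorem \ref{theo:terminal} follows from Proposition \ref{prop:eleven} and Examples \ref{ex:twelve} and \ref{ex:four} below.

\subsection{Dimension at most eleven}

It is known that an exact covering system whose moduli have no common factor, and which has more than one class, has at least thirteen classes (see \cite{GGRS}). Because the vertices of a simplex need not generate the lattice, we need a version for groups which are not cyclic.

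\begin{lemma}\label{lemma:thirteen}
Let $1\leq d\leq 11$. Let a finite abelian group $G$ be partitioned into cosets $C_0,\dots,C_d$ of subgroups $H_0,\dots,H_d$ such that the groups $G/H_i$ are cyclic. Then some subgroup of prime index contains all the $H_i$.
\end{lemma}
\begin{proof}
Put $n_i:=[G:H_i]$, numbered so that $n_0$ is the smallest. Let $\mathcal{E}_i$ be the set of subgroups of prime index which contain $H_i$. It has exactly one element for each prime divisor of $n_i$. Since $C_i\cap C_j=\emptyset$, we have $H_i+H_j\neq G$, so any two of the sets $\mathcal{E}_i$ meet.

Assume that no subgroup belongs to all of them. Then each $\mathcal{E}_i$ has at least two elements. From $\sum_i1/n_i=1$ we get $n_0\leq12$, hence $n_0\in\{6,10,12\}$. So $\mathcal{E}_0=\{K,K'\}$, where $K$ has index $2$ and $K'$ has odd prime index $p$. Choose $\alpha$ and $\beta$ such that $K'\notin\mathcal{E}_\alpha$ and $K\notin\mathcal{E}_\beta$. Then $K\in\mathcal{E}_\alpha$ and $K'\in\mathcal{E}_\beta$. A common element of $\mathcal{E}_\alpha$ and $\mathcal{E}_\beta$ has therefore a prime index $c\notin\{2,p\}$, which divides $n_\alpha$ and $n_\beta$. In particular the $n_i$ are not all equal to $12$, so $n_0<12$. Thus $n_0=2p$ and $H_0=K\cap K'$.

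Call the two cosets of $K$ {\em rows}, the $p$ cosets of $K'$ {\em columns}, and the intersection of row $i$ and column $j$ the {\em cell} $(i,j)$. Number them so that $C_0$ is the cell $(0,0)$. Since each $\mathcal{E}_i$ contains $K$ or $K'$, each part of the partition is of one of the following kinds:
\begin{itemize}
\item it is contained in a cell;
\item it is {\em horizontal}: it lies in a row and has the same number of points in each cell of this row;
\item it is {\em vertical}: it lies in a column and meets both cells of this column.
\end{itemize}
Horizontal parts lie in row $1$, and no vertical part lies in column $0$. The part $C_\alpha$ is horizontal. The part $C_\beta$ is vertical, say in column $1$.

At least $c$ parts meet the cell $(1,0)$. Indeed, take $y\in C_\alpha$ in this cell, and take $g\notin H_\alpha$ whose order is a power of $c$. The coset $y+\langle g\rangle$ lies in the cell and is not contained in any part. So each part contains at most a proportion $1/c$ of it. The same argument with $C_\beta$ shows that at least $c$ parts meet the cell $(0,1)$, and these are contained in column $1$.

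Each of the $p-2$ other columns $j$ contains at least two parts. Otherwise a single part lies in column $j$, and it contains the cell $(0,j)$. It is then either the whole column or this cell. The first case is impossible because $C_\alpha$ meets the column. In the second case the horizontal parts cover the cell $(1,j)$. They then also cover the cell $(1,1)$, which is impossible because $C_\beta$ meets it.

The parts that we have counted are distinct, and they are different from $C_0$. Since $c$ and $p$ are distinct odd primes, we get
$$d+1\geq 1+2c+2(p-2)=2(c+p)-3\geq13,$$
a contradiction.
\end{proof}

\begin{proposition}\label{prop:eleven}
If $(P,N)$ is extremal and $d\leq11$, then $(P,N')$ is a tree sum of terminal simplices for some lattice $N'\supseteq N$.
\end{proposition}
\begin{proof}
We use induction on $d$. By Proposition \ref{prop:split}, it is enough to show that an extremal simplex $(S,N)$ is terminal or becomes, for a finer lattice, a gluing of two extremal pairs.

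We use the notation of (\ref{eq:Gamma}) and put $G:=\Gamma/\bigoplus_i n_i\Z\varepsilon_i$. By Corollary \ref{coro:Gamma}, the sets $\{a\in G,\ r_i+a_i\equiv0\bmod n_i\}$ partition $G$. They are cosets of the kernels of the maps $a\mapsto a_i$ from $G$ to $\Z/n_i\Z$, which are surjective because $\one\in\Gamma$. By Lemma \ref{lemma:thirteen}, some surjection $\chi:G\to\Z/p\Z$, with $p$ prime, factors through all these maps. Hence $p$ divides all the $n_i$, and $\chi(a)=\chi(\one)a_i$ for all $i$. Thus
\begin{equation}\label{eq:modp}
a_0\equiv\dots\equiv a_d\bmod p\qquad\mbox{for all}\ a\in\Gamma .
\end{equation}
Each class modulo $p$ is a union of classes of the system. If each of them is a single class of the system, then $d+1=p=n_i$ for all $i$. In this case $\sum_i b_i=0$, the $b_i$ generate $N$ by (\ref{eq:modp}), and $(S,N)$ is terminal.

Otherwise, there is a class modulo $p$ for which the set $W$ of the indices $i$ such that $r_i$ lies in this class has $m+1\geq2$ elements. We have $\sum_{i\in W}1/n_i=1/p$. Put $o:=p\sum_{i\in W}b_i/n_i$, so that
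$$\sum_{i\in W}\frac{b_i-o}{n_i/p}=0\qquad\mbox{and}\qquad\frac op+\sum_{j\notin W}\frac{b_j}{n_j}=0 .$$
The simplices $S_1:=\conv(\{o\}\cup\{b_j,\ j\notin W\})$ and $S_2:=\conv(\{b_i-o,\ i\in W\})$ span complementary subspaces $L$ and $E$, of dimensions $d-m$ and $m$. With the notation of Section \ref{sec:classification}, $(S,N_1\oplus N_2)$ is the gluing of $(S_1,N_1)$ and $(S_2,N_2)$ at $o$.

Let $v\in x+N$. By Corollary \ref{coro:Gamma}, $v=\sum_i\frac{s_i}{n_i}b_i$ with $s=r+a$, $a\in\Gamma$, and $(s_i\bmod n_i)$ is exact. By (\ref{eq:modp}), the classes $s_i\bmod n_i$, $i\in W$, partition a class $s_*\bmod p$. Write $s_i=s_*+ps_i'$ for $i\in W$. The system $(s_i'\bmod n_i/p)_{i\in W}$ is exact, so $\sum_{i\in W}ps_i'/n_i=\frac m2+k$ for some $k\in\Z$, by Lemma \ref{lemma:sawtooth}. We get
$$v_2=\sum_{i\in W}\frac{s_i'}{n_i/p}(b_i-o)\qquad\mbox{and}\qquad
v_1-\frac m2o=\frac{s_*+pk}{p}\,o+\sum_{j\notin W}\frac{s_j}{n_j}b_j .$$
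The class $s_*\bmod p$ and the classes $s_j\bmod n_j$, $j\notin W$, also form an exact system. By Proposition \ref{prop:simplex}, the points $x_2$ and $x_1-\frac m2o$ are deep holes of $(S_2,N_2)$ and $(S_1,N_1)$.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:twelve}
({\em Terminal simplices do not suffice if $d\geq12$.})
We start from a classical exact covering system with thirteen classes (see \cite{Por}, \cite{GGRS}):
$$0,2\bmod6;\qquad1,3,5,7\bmod10;\qquad4\bmod15;\qquad9,10,16,22,28,29\bmod30 .$$
Split the last class into $d-11$ classes modulo $30(d-11)$. We get an exact system with $d+1$ classes whose moduli have no common factor. Let $S$ be an associated covering simplex. Its covering radius is $d/2$, and the barycentric coordinates of the origin are the $1/n_i$.

Assume that $S$ is, for some lattice, a tree sum of terminal simplices $S_1,\dots,S_k$, and use the notation of Definition \ref{def:tree}. Projecting on the two summands, we see that the vertices of $Q_j$ are those of $o_j+S_j$ and those of $Q_{j-1}$ other than $o_j$. So the number of vertices minus the dimension is unchanged at step $j$ if $o_j$ is a vertex of $Q_{j-1}$, and it increases by one otherwise. Since $Q_k$ is a simplex, all the $Q_j$ are simplices and all the $o_j$ are vertices. Step $j$ then replaces one barycentric coordinate $1/n$ of the origin by $h$ coordinates equal to $1/(hn)$, where $h=\dim S_j+1$. All the $n_i$ are thus multiples of $\dim S_1+1$, a contradiction.
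\end{example}

\begin{example}\label{ex:four}
({\em The refinement of the lattice is needed if $d\geq4$.})
Let $N=\Z^d$ and let $P$ be the convex hull of
$$\varepsilon_1,\quad\varepsilon_2,\quad\varepsilon_3,\quad\varepsilon_4,\quad-\varepsilon_1-\varepsilon_2-\varepsilon_3,\quad-\varepsilon_1-\varepsilon_2-\varepsilon_4,\quad\pm\varepsilon_5,\ \dots,\ \pm\varepsilon_d .$$
Put $o:=-(\varepsilon_1+\varepsilon_2)/2$ and $N':=N+\Z o$. The triangle $\conv(o,\varepsilon_1,\varepsilon_2)$, with the lattice generated by its vertices, is the covering simplex of moduli $(2,4,4)$. We get $(P,N')$ by gluing to it the segments $[-1,1](\varepsilon_3-o)$ and $[-1,1](\varepsilon_4-o)$ at $o$, and the segments $[-1,1]\varepsilon_j$, $j\geq5$, at the origin. By Theorem \ref{theo:main}, $\mu(P,N)=d/2$.

On $P$, the absolute values of the coordinates along these segments have sum at most $1$. So a point of $P\cap N'$ lies in the triangle or is an endpoint of one of the segments. Consequently, the origin is the only point of $P\cap N$ which is not a vertex.

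A polytope which is a tree sum, or which is in the list of \cite[Conjecture A]{CSS}, is the convex hull of simplices whose direction spaces are independent, each with a lattice point in its relative interior. For $(P,N)$, all these points would be the origin. The minimal linearly dependent sets of vertices would then be pairwise disjoint. This is false, since $\{\varepsilon_1,\varepsilon_2,\varepsilon_j,-\varepsilon_1-\varepsilon_2-\varepsilon_j\}$ is such a set for $j=3$ and for $j=4$.
\end{example}

\section{The discrete Hadwiger inequality and its equality cases}\label{sec:Hadwiger}

We now allow the vertices of a simplex to move along rational rays. Let $b_0,\dots,b_d$ be primitive vectors of $N$ and let $\ell_0,\dots,\ell_d$ be positive real numbers. Assume that $S:=\conv(b_0/\ell_0,\dots,b_d/\ell_d)$ is a simplex with the origin in its interior, and let $\lambda_i$ be the barycentric coordinates of the origin. Following \cite{CSS}, put
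$$\Surf(S):=\sum_{i=0}^d\Vol(\pi_i(S)),$$
where $\pi_i$ is the projection along $b_i$ and the volume refers to the lattice $\pi_i(N)$. The chord of $S$ through $b_i/\ell_i$ and the origin has lattice length $1/(\ell_i(1-\lambda_i))$, and $\Vol(S)$ is the product of this length and $\Vol(\pi_i(S))$. Hence
\begin{equation}\label{eq:surf}
\frac{\Surf(S)}{\Vol(S)}=\sum_{i=0}^d\ell_i(1-\lambda_i).
\end{equation}

Put $w_i:=\lambda_i/\ell_i$. We say that $q\in\R^{d+1}$ {\em tiles} if the intervals $[t-\ell_i,t)$, indexed by the $(i,t)$ such that $q_i+tw_i\in\Z$, form a partition of $\R$. If all the $\ell_i$ are equal to $1$, this is an exact covering system up to a translation.

\begin{theorem}\label{theo:Hadwiger}
We have
$$\mu(S,N)\leq\frac12\,\frac{\Surf(S)}{\Vol(S)} .$$
Equality holds if and only if there is $x\in N_{\R}$ such that every $q$ satisfying $\sum_iq_ib_i\in x+N$ tiles.
\end{theorem}
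\begin{proof}
Put $\varphi_q(t):=\sum_i\ell_i\{q_i+tw_i\}$. Since $\sum_iw_ib_i=0$, the $w_i$ are commensurable and $\varphi_q$ has a period $\tau>0$. This function is right continuous, has slope $1$ between its jumps, and has mean value $\frac12\sum_i\ell_i$. Let $c(q)$ be its minimum. The gauge $\nu_S(v)$ is the minimum of $\sum_i\ell_iq_i$ over the representations $v=\sum_iq_ib_i$ with $q_i\geq0$. Therefore
\begin{equation}\label{eq:cq}
\delta_S(x)=\min\Big\{c(q),\ \sum_iq_ib_i\in x+N\Big\}.
\end{equation}
Put $\psi:=\varphi_q-c(q)\geq0$. At a jump $t$, it drops by $J_t$, the sum of the $\ell_i$ such that $q_i+tw_i\in\Z$. The index $i$ occurs $\tau w_i$ times in a period. The net change of $\psi^2/2$ over a period is zero, so that
$$\tau\Big(\frac12\sum_i\ell_i-c(q)\Big)=\int_0^\tau\psi\,dt
=\sum_t\Big(J_t\psi(t)+\frac12J_t^2\Big)\geq\frac\tau2\sum_iw_i\ell_i^2 ,$$
where $t$ runs over the jumps in a period. This gives $c(q)\leq\frac12\sum_i\ell_i(1-\lambda_i)$.

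Equality holds if and only if each jump has a single index and $\psi$ vanishes at all the jumps. Since the slope is $1$, this happens exactly when each jump $t$ has a single index $i$ and the preceding jump is $t-\ell_i$, that is when $q$ tiles. Both assertions now follow from (\ref{eq:surf}) and (\ref{eq:cq}).
\end{proof}

\end{document}
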